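\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\EE}{\mathcal{E}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{introthm}{Theorem}
\newtheorem*{introcor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

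\begin{document}

\title[On rational points of derived equivalent K3 surfaces]{On rational points of derived equivalent K3 surfaces over $\C((t))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if two K3 surfaces over $\C((t))$ are derived equivalent and one of them has a rational point, then so does the other. This answers a question of Hassett and Tschinkel over that field, with no assumption on the monodromy or on the reduction. More precisely, the motivic integrals of the two surfaces have the same virtual Poincar\'e polynomial. The proof compares the $p$-adic volumes of infinitely many Hilbert schemes of points on the two surfaces. As an application, two K3 fibrations over a curve with derived equivalent generic fibres have the same orbifold base in the sense of Campana.
\end{abstract}

\maketitle

\section*{Introduction}

Hassett and Tschinkel \cite{HT1} asked whether a K3 surface that is derived equivalent to a K3 surface with a rational point must have a rational point itself. The analogous statement is false for twisted K3 surfaces \cite{ADPZ}, and for torsors under abelian varieties and hyperk\"ahler fourfolds \cite{AAFH}.

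Over the field $K=\C((t))$ the question is a geometric one: a K3 surface has a $K$-point exactly when the special fibre of a regular model has a component of multiplicity one. Several cases are known. The index, \emph{i.e.} the greatest common divisor of the multiplicities, is a derived invariant, and both surfaces have points if the monodromy has non-zero trace on the total cohomology \cite{HT1}. Isotrivial surfaces are treated in \cite{HT2}, by means of the equivariant geometry of cyclic group actions. There are, however, K3 surfaces over $K$ of index one without rational points (Remark \ref{r:example}), and they need not be isotrivial.

Our main result settles the question over $K$:

\begin{introthm}[Theorem \ref{t:main}]
Let $X$ and $Y$ be K3 surfaces over $K=\C((t))$, and assume that there is a $K$-linear exact equivalence $D^b(X)\simeq D^b(Y)$. Then
\[ X(K)\neq\emptyset\quad\Longleftrightarrow\quad Y(K)\neq\emptyset .\]
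Moreover, for suitable non-zero $2$-forms $\omega_X$ and $\omega_Y$, the motivic integrals of $\omega_X$ and $\omega_Y$ have the same virtual Poincar\'e polynomial.
\end{introthm}

We do not extend the equivalence to models of $X$ and $Y$. We use it instead to compare the Hilbert schemes $X^{[n]}$ and $Y^{[n]}$, for
\[ n=1+d\ell^2,\qquad \ell=1,2,3,\ldots, \]
where $d$ is a fixed positive integer. For these values of $n$, each Hilbert scheme is birational to the relative Picard variety of degree $n$ of a linear system of curves of genus $n$. The equivalence identifies two other components of these relative Picard schemes birationally (Proposition \ref{p:key}). After specialization to a $p$-adic field, and after twisting the measure by a Brauer class, all components of a relative Picard scheme have the same volume (Proposition \ref{p:twisted}). Hence $X^{[n]}$ and $Y^{[n]}$ have the same volume.

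The theorem is the missing case $\ell=0$. To reach it, we view the generating series of the volumes of the $X^{[n]}$ as a non-archimedean meromorphic function. The geometry of degenerations of K3 surfaces forces this function to tend to zero at the boundary of its disc of meromorphy (Proposition \ref{p:estimate}). Its coefficients are therefore sums of residues, and one can set $\ell=0$ on each circle of poles separately (Proposition \ref{p:extrapolate}).

The comparison of birational varieties through $p$-adic volumes goes back to Batyrev \cite{Bat}. The use of a Brauer class and of Tate duality to remove the dependence on the degree is due to Groechenig, Wyss and Ziegler \cite{GWZ}; it was applied to one-dimensional sheaves on surfaces by Carocci, Orecchia and Wyss \cite{COW}. Our formula for the volumes of Hilbert schemes is a variant of G\"ottsche's formula \cite{Got}, obtained as in the mass formulas of Bhargava and of Wood--Yasuda \cite{Bha,WY}; see also Pagano \cite{Pag} for motivic zeta functions of Hilbert schemes.\medskip

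Section \ref{s:app} contains two applications. The first is to motivic zeta functions (Corollary \ref{c:zeta}). The second is to multiple fibres:

\begin{introcor}[Corollary \ref{c:fibres}]
Let $\XX\to B$ and $\YY\to B$ be morphisms from smooth projective complex threefolds onto a smooth curve, whose generic fibres are derived equivalent K3 surfaces over $\C(B)$. Then for every $b\in B$ the least multiplicity of a component of $\XX_b$ equals the least multiplicity of a component of $\YY_b$.
\end{introcor}

\noindent\textbf{Notation.} We write $R=\C[[t]]$, $K=\C((t))$, $K_j=\C((t^{1/j}))$ and $x_+=\max(x,0)$. The virtual Poincar\'e polynomial $P(V)\in\ZZ[u]$ of a complex variety is the additive invariant that equals $\sum_i(-1)^ib_i(V)u^i$ when $V$ is smooth and projective.

\section{Degenerations of K3 surfaces}\label{s:deg}

In this section, $X$ is a K3 surface over $K$ and $\omega$ is a non-zero regular $2$-form on $X$.

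\subsection{The series $G_X$}\label{ss:series}

Choose a regular projective model $\XX$ of $X$ over $R$ whose special fibre $\XX_0=\sum_{i\in I}N_iE_i$ has strict normal crossings. Let $\mu_i$ be the order along $E_i$ of $\omega$, viewed as a rational section of $\omega_{\XX/R}$, and put
\[ \nu_i=\mu_i+1-N_i .\]
This is the order of $\omega$ as a rational section of the relative log canonical bundle. For $\emptyset\ne J\subseteq I$, put $E_J=\bigcap_{i\in J}E_i$ and $E_J^\circ=E_J\setminus\bigcup_{i\notin J}E_i$. A \emph{stratum} is a connected component of some $E_J$.

The Laurent polynomial
\[ I(X,\omega)=\sum_{N_i=1}P(E_i^\circ)\,u^{-2\mu_i} \]
is, up to a normalizing power of $u$, the virtual Poincar\'e polynomial of the motivic integral of Loeser and Sebag \cite{LS}. Each summand has leading coefficient $1$. Since $\XX$ is regular and $R$ is henselian, it follows that
\begin{equation}\label{e:points}
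X(K)\ne\emptyset\iff N_i=1\text{ for some }i\iff I(X,\omega)\ne0 .
\end{equation}

\begin{definition}\label{d:G}
For $j\geq1$, define integers $b_{j,e}$ by
\begin{equation}\label{e:phi}
\sum_{e\in\ZZ}b_{j,e}u^e=\sum_{\emptyset\neq J\subseteq I}\ \sum_{\substack{k\in\ZZ_{>0}^J\\ \sum k_iN_i=j}}P(E_J^\circ)\,(u^2-1)^{|J|-1}\,u^{-2-2\sum k_i\nu_i},
\end{equation}
and set
\[ G_X(z)=\sum_{n\geq0}G_{X,n}z^n=\prod_{j\geq1}\prod_{e\in\ZZ}(1-u^ez^j)^{-b_{j,e}}\ \in\ \ZZ[u^{\pm1}][[z]] .\]
\end{definition}

The form and the model are omitted from the notation. Note that
\begin{equation}\label{e:first}
G_{X,1}=u^{-2}I(X,\omega).
\end{equation}

\subsection{Essential components}

Put
\[ w=\min_i\nu_i/N_i,\qquad a_i=\nu_i-wN_i\geq0 ,\]
and call $E_i$ \emph{essential} if $a_i=0$.

The ratio $\nu/N$ is defined for every divisorial valuation of $K(X)$ extending the $t$-adic one. We use two standard properties of this weight function \cite{MN,NX}. It is unchanged when the valuation is extended to $K_j(X)$, provided $N$ still denotes the order of $t$. It is at least $w$, with equality exactly for the valuations that are monomial along a stratum cut out by essential components. We call these valuations essential too.

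\begin{theorem}[Kulikov \cite{Kul}, Persson--Pinkham \cite{PP}; \emph{cf.} \cite{HN} for the base $R$]\label{t:kulikov}
For some $j$, the surface $X_{K_j}$ has a regular proper model, in the category of algebraic spaces, with trivial relative canonical bundle and with reduced strict normal crossings special fibre. The special fibre is either a smooth K3 surface, or a reducible union of rational and elliptic ruled surfaces meeting along rational and elliptic curves.
\end{theorem}

\begin{lemma}\label{l:essential}
One of the following holds.
\begin{enumerate}[(i)]
\item Some two essential components meet, and every curve along which two essential components meet has genus at most $1$.
\item There is a unique essential component $E_0$, and it is birational to the quotient of a complex K3 surface $S$ by a finite cyclic group. If a component $Z$ of $E_0\cap E_i$ has positive genus, then $a_i=1/m$, where $m$ is the order of an automorphism of $S$ that fixes pointwise a curve dominating $Z$.
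\end{enumerate}
\end{lemma}

\begin{proof}
All components of the model of Theorem \ref{t:kulikov} are essential. So the residue field of an essential divisorial valuation of $K_j(X)$ is purely transcendental over the function field of a stratum of that model. It is thus the function field of a surface of irregularity at most $1$. The same bound follows over $K$, since irregularity cannot drop in a finite extension.

If two essential components of $\XX_0$ meet along a curve $Z$, blowing up $Z$ gives an essential component that is ruled over $Z$. Hence $Z$ has genus at most $1$, and (i) holds.

Suppose now that no two essential components meet. Then there are only finitely many essential divisorial valuations over $K$, and hence over $K_j$. The special fibre in Theorem \ref{t:kulikov} is therefore a smooth K3 surface $S$, and it gives the only essential valuation over $K_j$. So there is a single essential component $E_0$. The cyclic group $\Gamma=\mathrm{Gal}(K_j/K)$ acts on $\C(S)$, hence on $S$, and $\C(E_0)=\C(S)^\Gamma$.

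Let $Z\subseteq E_0\cap E_i$ have positive genus. A divisorial valuation of $\C(S)$ above $Z$ has non-rational residue field, so it is given by a curve $C\subset S$. Let $m$ be its ramification index, which is the order of the cyclic group of automorphisms of $S$ that come from $\Gamma$ and fix $C$ pointwise.

Choose $M>0$ with $Mw\in\ZZ$. The log pluricanonical form $t^{-Mw}\omega^{\otimes M}$ has divisor $\sum Ma_iE_i$. Its residue on $E_0$ is a rational $M$-canonical form of order $M(a_i-1)$ along $Z$. The pull-back of this residue to $S$ is, up to a non-zero constant, the restriction of the same form from the smooth model, so it has neither zeros nor poles. The Hurwitz formula along $C$ gives $mM(a_i-1)+M(m-1)=0$, that is, $a_i=1/m$.
\end{proof}

\subsection{Fixed curves}

\begin{lemma}\label{l:genus}
Suppose that an automorphism of finite order $m\geq3$ of a complex K3 surface fixes pointwise a curve of genus $g\geq5$. Then $g=5$ and $m\in\{3,6\}$.
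\end{lemma}

\begin{proof}
The automorphism acts faithfully on the normal bundle of the curve, so it is purely non-symplectic. We use two known results. A curve fixed by a purely non-symplectic automorphism of order $4$ has genus at most $3$ \cite{AS}. A curve fixed by a non-symplectic automorphism of odd prime order $p$ has genus at most $\tau/(2p-2)$, where $\tau\leq20$ is the rank of the orthogonal complement of the invariant lattice in $H^2$ \cite{AST}.

It follows that $m$ is divisible neither by $4$ nor by a prime $p\geq5$. Thus $3$ divides $m$, and the power of order $3$ has $g=5$ and $\tau=20$. If $9$ divided $m$, this lattice of rank $20$ would be a module over $\ZZ[e^{2\pi i/9}]$, which has rank $6$. This is impossible.
\end{proof}

\subsection{An estimate}

\begin{proposition}\label{p:estimate}
The finite sum
\[ A(\theta)=\sum_{j,e}b_{j,e}\,(e+2wj-\theta j)_+\qquad(\theta>0) \]
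tends to $+\infty$ as $\theta\to0$.
\end{proposition}

\begin{proof}
A stratum $Z\subseteq E_J$ contributes $u^4-b_1(Z)u^3+(\text{lower terms})$ to $P(E_J^\circ)(u^2-1)^{|J|-1}$. The lower terms do not contribute to $A(\theta)$, because $a_i\geq0$. Hence $A(\theta)=\sum_ZA_Z(\theta)$, where
\[ A_Z(\theta)=\sum_{k\in\ZZ_{>0}^J}\bigl((2-x_k)_+-b_1(Z)(1-x_k)_+\bigr),\qquad x_k=\sum_{i\in J}k_i(2a_i+\theta N_i).\]
If $\varepsilon$ of the indices in $J$ are essential, then $A_Z(\theta)=O(\theta^{-\varepsilon})$. If $b_1(Z)\leq2$, every term of $A_Z(\theta)$ is non-negative.

Suppose we are in case (i) of Lemma \ref{l:essential}. A stratum with $\varepsilon\geq2$ is a point or a curve of genus at most $1$, so its contribution is non-negative. There is at least one such curve. For this curve, the terms with $x_k\in[\frac12,\frac32]$ are at least $\frac12$, and their number grows like $\theta^{-2}$. The remaining strata contribute $O(\theta^{-1})$, so $A(\theta)\to+\infty$.

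Suppose we are in case (ii). The strata not contained in $E_0$ contribute $O(1)$. Since $b_1(E_0)=0$, we have
\[ A_{E_0}(\theta)=\frac{2}{N_0\theta}+O(1).\]
Points and rational curves contribute non-negatively. Let $Z\subset E_0\cap E_i$ be a stratum of genus $g>0$, and write $a_i=1/m$. Summing first over the index attached to $E_0$, we find
\begin{align*}
A_Z(\theta)&=\frac1{2N_0\theta}\sum_{k\geq1}\Bigl(\bigl(2-\tfrac{2k}m\bigr)_+^2-2g\bigl(1-\tfrac{2k}m\bigr)_+^2\Bigr)+O(1)\\
&=\frac{m-1}{6mN_0\theta}\bigl(4m-2-g(m-2)\bigr)+O(1).
\end{align*}
Here we used $\sum_{k\geq1}(m-k)_+^2=\frac16m(m-1)(2m-1)$ and $\sum_{k\geq1}(m-2k)_+^2=\binom m3$.

The number $4m-2-g(m-2)$ is positive if $m\leq2$ or $g\leq4$. In the remaining case, Lemma \ref{l:genus}, applied to the fixed curve dominating $Z$, gives $g=5$ and $m\leq6$, and the number is $8-m>0$. Thus $A(\theta)\geq 2/(N_0\theta)+O(1)$.
\end{proof}

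\section{Recovering the first coefficient}\label{s:extra}

We show that $G_{X,1}$ is determined by the coefficients $G_{X,n}$ with $n=1+d\ell^2$, $\ell\geq1$. This reduces the main theorem to a statement about large $n$; \emph{cf.} Remark \ref{r:reduction}.

\subsection{Admissible series}

Let $\Omega$ be the completion of an algebraic closure of $\QQ((u^{-1}))$. Its absolute value is trivial on $\QQ$ and satisfies $|u|>1$. Fix a compatible system of roots of $u$. We denote by $\|\cdot\|_r$ the Gauss norm of radius $r$, extended multiplicatively to meromorphic functions.

\begin{definition}
A series $G=\sum G_nz^n\in\Omega[[z]]$ is \emph{admissible} if it is the Taylor expansion of a meromorphic function on a disc $|z|<\rho$ such that:
\begin{enumerate}[(a)]
\item every pole is the product of a root of unity and a rational power of $u$;
\item $\|G\|_r\to0$ as $r\to\rho$.
\end{enumerate}
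\end{definition}

\begin{lemma}\label{l:adm}
The series $G_X$ is admissible, with $\rho=|u|^{2w}$.
\end{lemma}

\begin{proof}
For each $j$ only finitely many $b_{j,e}$ are non-zero, and by \eqref{e:phi} they satisfy $e\leq2-2wj$. So on a closed disc of radius $r<\rho$ the factors of $G_X$ tend uniformly to $1$. Thus $G_X$ is meromorphic on $|z|<\rho$ and satisfies (a). Since $\|1-u^ez^j\|_r=\max(1,|u|^er^j)$, we have
\[ \|G_X\|_r=|u|^{-A(\theta)}\quad\text{for }r=|u|^{2w-\theta}.\]
Condition (b) is now Proposition \ref{p:estimate}.
\end{proof}

\subsection{Extrapolation}

\begin{proposition}\label{p:extrapolate}
Let $G$ and $G'$ be admissible series, possibly with different radii, and let $d$ be a positive integer. If $G_n=G'_n$ for all $n=1+d\ell^2$ with $\ell\geq1$, then $G_1=G'_1$.
\end{proposition}

\begin{proof}
For $0<s<\rho$, let $W_s(n)$ be the $n$-th Taylor coefficient of the sum of the principal parts of $G$ at its poles of absolute value $s$. For $s\geq\rho$, put $W_s=0$. Expanding the powers of $(z-\alpha)^{-1}$ shows that, for all $n\geq0$,
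\begin{equation}\label{e:W}
W_s(n)=\sum_{|\alpha|=s}Q_\alpha(n)\,\alpha^{-n},
\end{equation}
where the sum is finite and the $Q_\alpha$ are polynomials over $\Omega$.

Let $r<\rho$ be an element of $|\Omega^*|$ such that $G$ has no pole on $|z|=r$. Subtracting from $G$ its principal parts in $|z|<r$ leaves a function that is analytic on $|z|\leq r$. On the circle $|z|=r$, the principal parts expand in negative powers of $z$ only. So this analytic function is the non-negative part of the Laurent expansion of $G$ on that circle, and its Gauss norm is at most $\|G\|_r$. Hence
\[ \Bigl|G_n-\sum_{s<r}W_s(n)\Bigr|\leq\|G\|_r\,r^{-n}.\]
This has two consequences. First, by (b),
\begin{equation}\label{e:sum}
G_n=\sum_sW_s(n)\qquad\text{for all }n\geq0 .
\end{equation}
Second, for every $s_0>0$ there is $r>s_0$ such that
\begin{equation}\label{e:tail}
\Bigl|G_n-\sum_{s\leq s_0}W_s(n)\Bigr|=O(r^{-n}).
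\end{equation}
Indeed, if $s_0<\rho$ we take $r$ slightly larger than $s_0$, and if $s_0\geq\rho$ the left-hand side is zero.

Define $W'_s$ in the same way for $G'$. We claim that $W_s(n)=W'_s(n)$ for all $s$ and all $n=1+d\ell^2$ with $\ell\geq0$. By \eqref{e:sum}, the case $\ell=0$ of this claim proves the proposition.

The radii $s$ at which $W_s$ or $W'_s$ is non-zero form a union of two increasing sequences, hence a well-ordered set. If the claim fails, there is thus a least radius $s_0$ at which it fails, say for $\ell=\ell_0$. By the hypothesis, the minimality of $s_0$ and \eqref{e:tail}, there is $r>s_0$ such that
\begin{equation}\label{e:small}
|W_{s_0}(n)-W'_{s_0}(n)|=O(r^{-n})\qquad(n=1+d\ell^2,\ \ell\geq1).
\end{equation}

By (a), the poles of $G$ and $G'$ of absolute value $s_0$ have the form $\zeta\alpha_0$, with $\alpha_0$ fixed and $\zeta^L=1$ for a fixed $L$. Restrict to $\ell\equiv\ell_0\pmod L$. Then $n$ is constant modulo $L$, and \eqref{e:W} gives
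\[ W_{s_0}(n)-W'_{s_0}(n)=Q(n)\,\alpha_0^{-n} \]
for a single polynomial $Q$. This polynomial is non-zero by the choice of $\ell_0$. The residue field of $\Omega$ has characteristic zero, so for all but finitely many integers $n$ the number $|Q(n)|$ is the maximum of the absolute values of the coefficients of $Q$. Since $|\alpha_0|=s_0<r$, this contradicts \eqref{e:small}.
\end{proof}

\begin{remark}\label{r:reduction}
By \eqref{e:points}, \eqref{e:first}, Lemma \ref{l:adm} and Proposition \ref{p:extrapolate}, the main theorem will follow once we find forms $\omega_X,\omega_Y$ and an integer $d>0$ such that $G_{X,n}=G_{Y,n}$ for all $n=1+d\ell^2$, $\ell\geq1$.
\end{remark}

\section{Sheaves supported on curves}\label{s:curves}

\subsection{Relative Picard varieties}\label{ss:pic}

Let $X$ be a K3 surface over a field of characteristic zero, with a non-zero $2$-form $\omega$. Let $D$ be twice a nef and big divisor on $X$. The integer $g=D^2/2+1$ is then odd. The linear system $|D|$ has dimension $g$ and no base points, and its general member is a smooth connected curve of genus $g$ \cite[Chapter 2]{Huy}.

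Let $U\subset|D|$ be the open set of smooth curves, and let
\[ \Pic^e(X,D)\longrightarrow U \]
be the relative Picard variety of degree $e$. It carries two further structures.

First, the relative Picard stack is a $\mathbb G_m$-gerbe over it. We denote its class by $\alpha_e\in\Br(\Pic^e(X,D))$.

Second, the tangent space at a point above a curve $C$ is an extension of $H^0(C,N_{C/X})$ by $H^1(C,\OO_C)$. The form $\omega$ identifies $N_{C/X}$ with $\omega_C$, so these two spaces are Serre dual. This trivializes the determinant of the tangent space, and defines a volume form $\eta_e$. Locally on $U$, it is the product of a top form on $U$ and a translation-invariant relative top form, neither of which depends on $e$.

We recall two descriptions of $\eta_e$; see \cite{Muk1,Bea}.
\begin{enumerate}
\item View a line bundle $N$ on $C$ as a simple sheaf on $X$. For Mukai's symplectic form on $\Ext^1_X(N,N)$, the subspace $H^1(C,\OO_C)$ is isotropic, and its pairing with the quotient $H^0(C,N_{C/X})$ is the one above, up to sign. So $\pm\eta_e$ is the Pfaffian of Mukai's form.
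\item General points $x_1,\ldots,x_g$ of $X$ lie on a unique curve $C\in U$, and $\{x_i\}\mapsto\OO_C(\sum x_i)$ is a birational map $X^{[g]}\dashrightarrow\Pic^g(X,D)$. For the symplectic form on $X^{[g]}$ induced by $\omega$, the subspace $\bigoplus T_{x_i}C$ is isotropic, and its pairing with $H^0(C,N_{C/X})$ is Serre duality written as a sum of residues. So $\pm\eta_g$ pulls back to the Pfaffian of this symplectic form.
\end{enumerate}

\begin{lemma}\label{l:smooth}
Assume that the ground field is algebraically closed. Let $N$ be a simple sheaf on $X$, pure of dimension one, with $c_1(N)=D$. Then a general deformation of $N$ is a line bundle on a smooth curve.
\end{lemma}

\begin{proof}
By \cite{Muk1}, the moduli space of simple sheaves is smooth and symplectic of dimension $D^2+2=2g$ at $N$. Let $T$ be a connected \'etale neighbourhood of $N$ carrying a universal family $\mathcal N$ of pure sheaves. The Fitting support defines a morphism $T\to|D|$.

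Up to a non-zero constant, the symplectic form is obtained from $\omega$ by the correspondence $\mathrm{ch}_2(\mathcal N)$ \cite[\S\S10.3--10.4]{HL}. Let $T_0$ be a smooth locally closed subvariety of the fibre over a curve $C$. Over $T_0$, the class $\mathrm{ch}_2(\mathcal N)$ is represented by a cycle supported on $T_0\times C$. Since $\omega$ pulls back to zero under any map that factors through a curve, $T_0$ is isotropic.

The fibres of $T\to|D|$ therefore have dimension at most $g$, and the morphism is dominant. A pure sheaf whose Fitting support is a smooth curve is a line bundle on that curve.
\end{proof}

\subsection{Partners as moduli spaces}

Over an algebraically closed field, the next lemma is due to Mukai and Orlov; see \cite[Chapter 16]{Huy}. We check that it holds over $K$. Since $\Br(K)=0$, every Galois-invariant divisor class comes from a line bundle defined over $K$.

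\begin{lemma}\label{l:moduli}
Let $X$ and $Y$ be derived equivalent K3 surfaces over $K$. There are an ample divisor $H$ on $X$ and a sheaf $\EE$ on $X\times Y$, flat over $Y$, such that every geometric fibre $\EE_y$ is torsion-free and Gieseker $H$-stable, and the integral functor $\Phi_\EE\colon D^b(X)\to D^b(Y)$ is an equivalence.
\end{lemma}

\begin{proof}
An equivalence $\Psi\colon D^b(Y)\to D^b(X)$ has a kernel defined over $K$, by Orlov's theorem. Let $v=(r,L,a)$ be the image of the Mukai vector of a geometric point. It is isotropic and Galois-invariant. After composing $\Psi$ with tensor products by line bundles, the spherical twist along $\OO_X$ and shifts, we may assume that $r>0$.

The Mukai vector $(r',L',a')$ of $\Psi(\OO_Y)$ pairs with $v$ to give $-1$. So $\gcd(r,L\cdot L',a)=1$. Adding to $L'$ a large multiple of $r$ times an ample divisor, we get an ample divisor $H$ with $\gcd(r,L\cdot H,a)=1$. Every $H$-semistable sheaf with Mukai vector $v$ is then stable, and the moduli space $M=M_H(v)$ is a K3 surface over $K$ \cite[Chapter 10]{Huy}. It has a universal sheaf over $K$, by the construction of \cite[\S4.6]{HL} applied to the class of $\Psi(\OO_Y)^\vee$. This sheaf induces an equivalence in either direction.

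It remains to see that $M\cong Y$. Fix an isomorphism of fields $\overline K\cong\C$. The composite equivalence $D^b(Y)\to D^b(M)$ preserves the class of a point. It therefore induces a Hodge isometry $h\colon H^2(Y_{\overline K},\ZZ)\to H^2(M_{\overline K},\ZZ)$, which is Galois-equivariant on \'etale cohomology.

In the group generated by $-1$ and the reflections in $(-2)$-curves, there is a unique element $\gamma$ such that $\gamma h$ maps the ample cone to the ample cone. The Galois group preserves both cones, so by uniqueness it commutes with $\gamma$. By the global Torelli theorem, $\gamma h$ is induced by a unique isomorphism over $\overline K$. By uniqueness again, this isomorphism descends to $K$.
\end{proof}

\subsection{Comparing Picard varieties}

\begin{proposition}\label{p:key}
Let $X$ and $Y$ be derived equivalent K3 surfaces over $K$. There are non-zero $2$-forms $\omega_X,\omega_Y$ and nef and big divisors $H_X,H_Y$, with $H_X^2=H_Y^2$, such that the following holds. For every $\ell\geq1$, there are integers $e,e'$ and a birational map over $K$
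\[ \Pic^e(X,2\ell H_X)\dashrightarrow\Pic^{e'}(Y,2\ell H_Y) \]
which, on dense open subsets, identifies $\alpha_e$ with $\alpha_{e'}$ and $\eta_e$ with $\pm\eta_{e'}$.
\end{proposition}

\begin{proof}
Take $H$ and $\EE$ as in Lemma \ref{l:moduli}, and put $\Phi=\Phi_\EE[1]$. Unless stated otherwise, sheaves and points are taken over $\overline K$.\smallskip

\emph{Step 1: the forms.} A choice of $\omega_X$ and $\omega_Y$ gives trace maps $\tr\colon\Ext^2(N,N)\to\overline K$ realizing Serre duality on both surfaces. By uniqueness of Serre functors, the traces on $Y$ and the traces transported from $X$ by $\Phi$ differ by an automorphism of the identity functor.

This automorphism acts by a scalar on each simple sheaf. Every simple sheaf has a non-zero map to some $\OO_y$, and $\OO_Y$ has a non-zero map to every $\OO_y$. So all these scalars are equal to the one on $\OO_Y$, which lies in $K^*$. We rescale $\omega_Y$ to make it $1$. Then $\Phi$ preserves Mukai's form on $\Ext^1(N,N)$, up to sign, whenever $N$ and $\Phi(N)$ are simple sheaves.\smallskip

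\emph{Step 2: transforms of one-dimensional sheaves.} Let $N\neq0$ be a pure one-dimensional sheaf on $X$. Each $\EE_y$ has a locally free resolution of length one, and is locally free outside a finite set. Since $N$ is pure, $\mathcal Tor_1(\EE_y,N)=0$. The derived fibre of $\Phi_\EE(N)$ at $y$ is thus $R\Gamma(X,\EE_y\otimes N)$, which lies in degrees $0$ and $1$. So $\Phi_\EE(N)$ is locally a two-term complex of vector bundles in those degrees. It follows that if
\begin{equation}\label{e:van}
H^*(X,\EE_y\otimes N)=0
\end{equation}
for some $y$, then $\Phi(N)$ is a pure one-dimensional sheaf whose support misses $y$.\smallskip

\emph{Step 3: the divisors.} Let $y\in Y$. By the Mehta--Ramanathan theorem \cite[\S7.2]{HL}, the sheaf $\EE_y$ restricts to a semistable vector bundle on a general smooth curve $C_y$ in a suitable multiple of $|H|$. By a theorem of Faltings \cite{Fal}, a semistable bundle on a curve has no cohomology after tensoring with a suitable non-zero vector bundle. So some vector bundle $V_y$ on $C_y$ satisfies \eqref{e:van} at $y$.

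The Mukai vector of $V_y$ has the form $(0,cH,s)$ with $c>0$. Since $\EE_y$ has positive rank, the equation $\chi(\EE_y\otimes V_y)=0$ determines $s/c$. These Mukai vectors are therefore positive multiples of one another.

Fix $y_0$, and put
\[ H_X=c_1(V_{y_0}),\qquad H_Y=c_1(\Phi(V_{y_0})),\]
where $V_{y_0}$ is viewed as a sheaf on $X$. Both classes are Galois-invariant, $H_X$ is ample, and $H_Y^2=H_X^2>0$ because $\Phi$ preserves the Mukai pairing. For every $y$, the support of $\Phi(V_y)$ is an effective divisor that misses $y$ and whose class is a positive multiple of $H_Y$. So $H_Y$ is nef.\smallskip

\emph{Step 4: the birational map.} The stack of vector bundles on $C_{y_0}$ of given rank and degree is irreducible. Stability and \eqref{e:van} are open conditions, and $C_{y_0}$ has genus at least $2$. So $V_{y_0}^{\oplus2\ell}$ deforms to a stable bundle $N$ on $C_{y_0}$ satisfying \eqref{e:van} at $y_0$.

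Now $N$ and $\Phi(N)$ are simple pure one-dimensional sheaves, with first Chern classes $2\ell H_X$ and $2\ell H_Y$, and $\Phi$ identifies their deformations. We apply Lemma \ref{l:smooth} on both surfaces. A general deformation of $N$ is a line bundle on a smooth curve in $X$, and its transform is a line bundle on a smooth curve in $Y$. Call their degrees $e$ and $e'$.

The two relative Picard stacks are irreducible open substacks of the stacks of simple sheaves on $X$ and on $Y$. We have shown that the open substack of the first that $\Phi$ maps into the second is non-empty. Since $\Phi$ is an equivalence defined over $K$, it induces an isomorphism over $K$ between dense open substacks, compatible with scalar automorphisms. This gives the birational map and identifies the Brauer classes. It identifies the volume forms up to sign, by Step 1 and description (1) in \S\ref{ss:pic}.
\end{proof}

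\section{The volumes of the Hilbert schemes}\label{s:main}

In this section we prove the main result:

\begin{theorem}\label{t:main}
Let $X$ and $Y$ be derived equivalent K3 surfaces over $K$, and let $\omega_X,\omega_Y$ be as in Proposition \ref{p:key}. Then $I(X,\omega_X)=I(Y,\omega_Y)$. In particular, $X(K)\ne\emptyset$ if and only if $Y(K)\ne\emptyset$.
\end{theorem}

We first compute the volume of a Hilbert scheme over a $p$-adic field in two ways. Let $F$ be a finite extension of $\QQ_p$ with residue field $\FF_q$. We normalize absolute values so that a uniformizer has absolute value $q^{-1}$, and Haar measure so that $\OO_F$ has measure $1$. For a K3 surface $X$ over $F$ with a non-zero $2$-form $\omega$, let $\vol X^{[n]}(F)$ be the volume of $X^{[n]}(F)$ for the Pfaffian of the induced symplectic form. Proper closed subvarieties have measure zero.

\subsection{Twisted volumes}

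For a smooth projective geometrically connected curve $C$ over $F$, let
\[ \delta\colon\Pic_C(F)\to\Br(F) \]
be the homomorphism that measures the obstruction to representing a point of the Picard scheme by a line bundle.

\begin{theorem}[Lichtenbaum \cite{Lic}]\label{t:lich}
The homomorphism $\delta$ vanishes on $\Pic^0_C(F)$ if and only if $\Pic^1_C(F)\neq\emptyset$. If $\Pic^1_C(F)\neq\emptyset$ and the genus of $C$ is odd, then $C$ has a line bundle of degree one.
\end{theorem}

The first assertion is Tate duality applied to the torsor $\Pic^1_C$. The second is a case of the period-index relations of \emph{loc. cit.} The following argument is that of \cite{GWZ,COW}.

\begin{proposition}\label{p:twisted}
Let $X$, $\omega$, $D$ and $g$ be as in \S\ref{ss:pic}, over $F$. For every $e$, the volume of $\Pic^e(X,D)(F)$ is finite, and
\[ \int_{\Pic^e(X,D)(F)}\exp\bigl(2\pi i\,\inv\alpha_e(x)\bigr)\,|\eta_e|\ =\ \vol X^{[g]}(F).\]
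\end{proposition}

\begin{proof}
The map $N\mapsto N^{\otimes(2g-2)}\otimes\omega_C^{-e}$ is a finite \'etale morphism $\Pic^e(X,D)\to\Pic^0(X,D)$, and it pulls $\eta_0$ back to $(2g-2)^g\eta_e$. In characteristic zero, a rational top form is regular on a smooth proper model if and only if its pull-back under a dominant generically finite map is. The form $\eta_g$ is regular on $X^{[g]}$. So $\eta_0$, and then every $\eta_e$, is regular on a smooth proper model. All the volumes are therefore finite, and we may integrate fibrewise over $U(F)$.

On the fibre over a curve $C$, the class $\alpha_e(x)$ is $\delta(x)$, up to a universal sign. If $\Pic^1_C(F)=\emptyset$, the integrand defines a non-trivial character of $\Pic^0_C(F)$ by Theorem \ref{t:lich}. The set $\Pic^e_C(F)$ is empty or a coset of this group, so the fibre integral is zero. If $\Pic^1_C(F)\ne\emptyset$, then $\delta=0$ by Theorem \ref{t:lich}, because $g$ is odd. The fibre integral is then the volume of $\Pic^0_C(F)$.

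The integral is thus independent of $e$. For $e=g$, almost every point comes from a subscheme of $X$ defined over $F$, hence from a line bundle. So the integrand is $1$ almost everywhere, and we conclude by description (2) in \S\ref{ss:pic}.
\end{proof}

\subsection{The generating series}

Assume now that $F$ is unramified over $\QQ_p$, and that $X$ has a regular proper model over $\OO_F$ whose special fibre $\sum N_iE_i$ has strict normal crossings. Define $\mu_i$, $\nu_i$ and $E_J^\circ$ as in \S\ref{ss:series}. For a power $Q$ of $q$, put
\[ \varphi_j(Q)=\sum_{J\neq\emptyset}\ \sum_{\substack{k\in\ZZ_{>0}^J\\ \sum k_iN_i=j}}\#E_J^\circ(\FF_Q)\,(Q-1)^{|J|-1}\,Q^{-1-\sum k_i\nu_i}.\]

\begin{proposition}\label{p:series}
Assume that $p>n$ and that $p$ divides none of the $N_i$. Then $q^n\vol X^{[n]}(F)$ is the coefficient of $z^n$ in
\[ \exp\Bigl(\sum_{f,j\geq1}\frac1f\,\varphi_j(q^f)\,z^{fj}\Bigr).\]
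\end{proposition}

\begin{proof}
Almost every point of $X^{[n]}(F)$ is a set of closed points of $X$ of total degree $n$. For a finite extension $L/F$, the closed points with residue field $L$ are parametrized by $X(L)/\Aut(L/F)$, up to measure zero.

Write $\omega=h\,dx\wedge dy$ locally, and expand $x$ and $y$ in an $\OO_F$-basis $(\beta_i)$ of $\OO_L$. The induced symplectic form is $\sum\mathrm{Tr}(h\beta_i\beta_j)\,dx_i\wedge dy_j$. Its Pfaffian is $\pm N_{L/F}(h)\,d_{L/F}$, where $d_{L/F}$ is the discriminant. Hence
\begin{equation}\label{e:mass}
\sum_n\vol X^{[n]}(F)\,z^n=\exp\Bigl(\sum_L\frac{|d_{L/F}|}{\#\Aut(L/F)}\,z^{[L:F]}\int_{X(L)}|\omega|_L\Bigr),
\end{equation}
where $L$ runs through the isomorphism classes of finite extensions of $F$.

Only extensions of degree at most $n$ matter, and these are tame. Fix the residue degree $f$ and the ramification index $j$, put $Q=q^f$, and let $F_f$ be the unramified extension of degree $f$. Then $|d_{L/F}|=Q^{1-j}$. The sum over these $L$, with weights $1/\#\Aut(L/F)$, equals $1/f$ times the average over the fields
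\[ L_c=F_f(\varpi),\qquad\varpi^j=cp,\qquad c\in\mu_{Q-1}.\]

We compute the volume of $X(L_c)$. At a point $x\in E_J^\circ(\FF_Q)$, the completed local ring of the model over $\OO_{F_f}$ is
\[ \OO_{F_f}[[x_1,x_2,x_3]]/(\psi),\qquad\psi=p-\epsilon\prod_{i\in J}x_i^{N_i},\]
where $\epsilon$ is a unit and we identify $J$ with a subset of $\{1,2,3\}$. The form $\omega$ is a unit times $\prod_{i\in J}x_i^{\mu_i}\cdot dx_1dx_2dx_3/d\psi$.

Consider the $L_c$-points reducing to $x$ at which $x_i$ has valuation $k_i$ for $i\in J$. Necessarily $\sum k_iN_i=j$. Substitute $x_i=\varpi^{k_i}y_i$ with $y_i$ a unit for $i\in J$, and $x_i=\varpi y_i$ for $i\notin J$. The equation $\varpi^{-j}\psi=0$ reduces to
\[ c^{-1}=\epsilon(x)\prod_{i\in J}y_i^{N_i},\]
which is smooth because $p\nmid N_i$. Let $s_c$ be its number of solutions in $(\FF_Q^*)^J$. By Hensel's lemma, the points under consideration have volume
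\[ Q^{-\sum k_i\mu_i}\cdot Q^{\,j-\sum k_i-(3-|J|)}\cdot Q^{-2}\,Q^{3-|J|}s_c\ =\ Q^{-2-\sum k_i\nu_i}s_c .\]
The average of $s_c$ over $c$ is $(Q-1)^{|J|-1}$. So the average volume of $X(L_c)$ is $Q^{-1}\varphi_j(Q)$, and the pair $(f,j)$ contributes $\frac1f\varphi_j(q^f)(z/q)^{fj}$ to the exponent in \eqref{e:mass}. Replacing $z$ by $qz$ gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Choose models $\XX$ and $\YY$ as in \S\ref{ss:series}, and put $d=2H_X^2$, with $H_X$ as in Proposition \ref{p:key}. The curves in $|2\ell H_X|$ and $|2\ell H_Y|$ have genus $1+d\ell^2$. By Remark \ref{r:reduction}, it suffices to prove:

\begin{claim}
For every $\ell\geq1$ and $n=1+d\ell^2$, we have $G_{X,n}=G_{Y,n}$.
\end{claim}

\begin{proof}
Fix $\ell$. The homomorphism $\ZZ[t]\to R$ is regular. By N\'eron--Popescu desingularization, $R$ is therefore a filtered colimit of smooth $\ZZ[t]$-algebras $A$. Then $K$ and $\C$ are the colimits of the rings $A[1/t]$ and $A/tA$. We may thus choose $A$ so that the following hold.
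\begin{itemize}
\item Both models descend to flat projective local complete intersections over $A$, which are families of K3 surfaces over $A[1/t]$.
\item The Cartier divisors $E_i$ and the $2$-forms descend, together with the identities $\mathrm{div}(t)=\sum N_iE_i$ and $\mathrm{div}(\omega)=\sum\mu_iE_i$.
\item Each $E_J$ descends to a smooth projective scheme of relative dimension $3-|J|$ over $A/tA$, whose geometric fibres have the Betti numbers of $E_J$.
\item The nef and big divisors and the birational map of Proposition \ref{p:key} descend to $A[1/t]$. The map is an isomorphism of fibrewise dense open sets, matching the Brauer classes and, up to sign, the volume forms.
\item The integer $n!$ and all multiplicities $N_i$ are invertible in $A$.
\end{itemize}

Choose a closed point of $\mathrm{Spec}(A/tA)$, with residue field $\FF_q$ of characteristic $p$. Since $A$ is smooth over $\ZZ[t]$, this point lifts to a homomorphism $A\to W(\FF_q)$ sending $t$ to $p$. By base change we obtain two K3 surfaces $X'$ and $Y'$ over $F=W(\FF_q)[1/p]$. Their models are regular with strict normal crossings special fibres, because each $E_J$ is regular of codimension $|J|$ and is cut out by $|J|$ equations. The integers $N_i$ and $\nu_i$ are unchanged.

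Let $F_r$ be the unramified extension of $F$ of degree $r$. The birational map identifies the twisted integrals of Proposition \ref{p:twisted} for $X'$ and $Y'$. Hence
\begin{equation}\label{e:equal}
\vol X'^{[n]}(F_r)=\vol Y'^{[n]}(F_r)\qquad\text{for all }r\geq1 .
\end{equation}

Apply inclusion-exclusion and the Weil conjectures to the varieties $E_J$ attached to $X'$. This gives finite sums
\[ \varphi_j(q^r)=\sum_\gamma m_{j,\gamma}\gamma^r,\]
where the $\gamma$ are Weil $q$-numbers and the $m_{j,\gamma}$ are integers. By \eqref{e:phi}, the sum of the $m_{j,\gamma}$ over the $\gamma$ of weight $e$ is $b_{j,e}$.

Let $\Lambda$ be the integral group ring of the multiplicative group of Weil $q$-numbers, and let $\xi_X\in\Lambda$ be the coefficient of $z^n$ in
\[ \prod_{j,\gamma}(1-[\gamma]z^j)^{-m_{j,\gamma}}.\]
By Proposition \ref{p:series}, the ring homomorphism $[\gamma]\mapsto\gamma^r$ sends $\xi_X$ to $q^{rn}\vol X'^{[n]}(F_r)$. Define $\xi_Y$ likewise. The sequences $r\mapsto\gamma^r$ are linearly independent, so \eqref{e:equal} gives $\xi_X=\xi_Y$. Finally, the ring homomorphism $[\gamma]\mapsto u^{\mathrm{weight}(\gamma)}$ sends $\xi_X$ to $G_{X,n}$ and $\xi_Y$ to $G_{Y,n}$.
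\end{proof}

This completes the proof of Theorem \ref{t:main}.\qed

\begin{remark}\label{r:example}
The index does not detect rational points on K3 surfaces over $K$. For any sextic form $h$ over $R$, consider the double plane
\[ t\,y^2=x_0^6+t^2x_1^6+t^4x_2^6+t^5h(x_0,x_1,x_2).\]
If $(x_0,x_1,x_2)\in R^3$ is primitive, the right-hand side has valuation $0$, $2$ or $4$. So there is no $K$-point. Over $K_3$, after rescaling the $x_i$, the branch curve reduces to the Fermat sextic. It is therefore smooth, and has $K_3$-points. So the surface is a K3 surface with points of degrees $2$ and $3$, and its index is one.
\end{remark}

\section{Applications}\label{s:app}

\subsection{Motivic zeta functions}

The motivic zeta function of $(X,\omega)$ is the generating series of the motivic integrals of $\omega$ over the fields $K_j$; see \cite{HN}.

\begin{corollary}\label{c:zeta}
Let $X$ and $Y$ be derived equivalent K3 surfaces over $K$, and let $\omega_X,\omega_Y$ be as in Proposition \ref{p:key}. Then
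\[ \sum_{j\geq1}I(X_{K_j},\omega_X)\,T^j=\sum_{j\geq1}I(Y_{K_j},\omega_Y)\,T^j .\]
In particular, $X$ and $Y$ have points over the same finite extensions of $K$.
\end{corollary}

\begin{proof}
The conclusion of Proposition \ref{p:key} is stable under base change. So Theorem \ref{t:main} applies over each $K_j$, with the same pair of forms.
\end{proof}

\subsection{Multiple fibres}

Let $f\colon\XX\to B$ be a fibration of a smooth projective complex variety over a smooth curve, and let $m_b(f)$ be the least multiplicity of a component of the fibre over $b$. The \emph{orbifold base} of $f$, in the sense of Campana \cite{Cam}, is the pair
\[ \Bigl(B,\ \sum_b\bigl(1-\tfrac1{m_b(f)}\bigr)\,b\Bigr).\]

\begin{corollary}\label{c:fibres}
Let $f\colon\XX\to B$ and $f'\colon\YY\to B$ be two such fibrations, whose generic fibres are derived equivalent K3 surfaces over $\C(B)$. Then $m_b(f)=m_b(f')$ for all $b\in B$. In other words, $f$ and $f'$ have the same orbifold base.
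\end{corollary}

\begin{proof}
Identify the completion of $\C(B)$ at $b$ with $K$. A $K_j$-point of the generic fibre of $f$ is a formal arc meeting $\XX_b$ with multiplicity $j$. Since $\XX$ is smooth, $j\geq m_b(f)$. Conversely, an arc transverse to a component of least multiplicity at a general point gives a $K_j$-point with $j=m_b(f)$. So $m_b(f)$ is the least $j$ for which the generic fibre has a $K_j$-point, and the result follows from Corollary \ref{c:zeta}.
\end{proof}

\end{document}
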